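\documentclass[letterpaper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Krew}{Krew}
\DeclareMathOperator{\Nar}{Nar}
\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\Park}{Park}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hilb}{Hilb}
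\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}

\title{$q$-Kreweras numbers and cyclic sieving for well-generated reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a $q$-Kreweras number to each parabolic subgroup of an irreducible well-generated complex reflection group. These numbers have a uniform closed formula and nonnegative coefficients, and they exhibit cyclic sieving on generalized non-crossing partitions. This extends a theorem of Kim on coincidental Coxeter groups. The proof realizes non-crossing parking functions as the fixed points of an explicit polynomial map, which establishes the intermediate form of the parking conjecture of Armstrong, Reiner, and Rhoades. We also prove the cyclic sieving conjecture of Reiner and Sommers for all Weyl groups, and we determine the $q$-Kreweras numbers attached to limit symbols for $G(r,1,n)$.
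\end{abstract}

\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\maketitle
\renewcommand\contentsname{}
\tableofcontents

\section{Introduction}
The Catalan numbers count non-crossing partitions of points on a circle. Recording the number of blocks refines them to the Narayana numbers, and recording the sizes of the blocks refines them further to the Kreweras numbers.

This picture extends to an irreducible well-generated complex reflection group $W$, with degrees $d_1\leq\cdots\leq d_n=h$. Its $q$-Catalan number with parameter $t$ is
\[\Cat(W,t;q)=\prod_{i=1}^n\frac{[t-1+d_i]}{[d_i]},\qquad [k]=\frac{1-q^k}{1-q}.\]
For $t=sh+1$ the objects being counted form the set $\NC^{(s)}(W)$ of chains $w_1\leq\cdots\leq w_s$ of non-crossing partitions \cite{arm09}, on which the $sh$-th roots of unity act. The value $\Cat(W,sh+1;\omega)$ is the number of chains fixed by $\omega$. This cyclic sieving phenomenon was verified case by case, by Bessis and Reiner \cite{br11} for $s=1$ and by Krattenthaler and M\"uller \cite{km13} in general.

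The role of the block sizes is played by the \emph{type} of a chain, which is the $W$-orbit of the fixed space of $w_1$. The number of chains of each type is known for real $W$ \cite{ar04,rho14,djv23}. Bessis and Reiner \cite[Section 6]{br11} asked for $q$-analogues of these numbers which exhibit cyclic sieving for every well-generated group.

There are two partial answers. For Weyl groups, Reiner and Sommers \cite{rs18} expanded a graded representation $\cH_t$ in terms of the Green functions of Springer theory and took the coefficients as $q$-Kreweras numbers. They conjectured cyclic sieving \cite[Conjecture 1.4]{rs18} and proved it in the classical types. Kim \cite{kim20} used instead the Green functions attached to Shoji's limit symbols. For the coincidental Coxeter groups $A_{n-1}$, $BC_n$, $H_3$, and $I_2(m)$ he obtained closed formulas, a positivity criterion, a refinement of the $q$-Narayana numbers of \cite{rss21}, and cyclic sieving. He also asked for an extension to complex reflection groups. To our knowledge the question of Bessis and Reiner has remained open for $F_4$, $H_4$, $E_6$, $E_7$, $E_8$ and for the non-real groups in general.

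In this paper we answer it for every irreducible well-generated $W$. We define $\Krew(W,X,t;q)$ for each flat $X$ by a single formula \eqref{eq:def}. For the groups treated by Kim it differs from his number for the corresponding parabolic subgroup only by a power of $q$. Our main results are the following.
\begin{enumerate}[label=\textbullet]
\item Theorem \ref{thm:pos}: $\Krew(W,X,t;q)\in\bN[q]$ for all very good $t$.
\item Theorem \ref{thm:nar}: for all coincidental groups, real or not, these numbers refine the $q$-Narayana numbers modulo $q^{sh}-1$.
\item Theorem \ref{thm:cyc}: $\Krew(W,X,sh+1;q)$ exhibits cyclic sieving on the chains of type $X$.
\item Theorem \ref{thm:weyl}: the conjecture of Reiner and Sommers holds for all Weyl groups.
\item Theorem \ref{thm:park}: the non-crossing parking functions are the fixed points of an explicit equivariant map $\theta$ of degree $sh+1$.
\item Theorem \ref{thm:limit}: Kim's theorems on limit symbols extend to $G(r,1,n)$, except that for $r\geq3$ some of the numbers vanish identically.
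\end{enumerate}

Theorem \ref{thm:park} is the source of all our cyclic sieving results. For real $W$ it is the intermediate form of the parking conjecture of Armstrong, Reiner, and Rhoades \cite{arr15,rho14}, which was known for the infinite families \cite{rho17}. Stack \cite{sta25} extended the parking spaces to well-generated groups and compared them as representations, case by case. Equivariant maps of degree $sh+1$ without nonzero zeros are usually obtained from rational Cherednik algebras \cite{gg12,sw26}. We build ours from a power of the discriminant matrix $M$. A point is then fixed by $\theta$ exactly when each eigenvalue of $M$ there is $0$ or an $s$-th root of unity, and Bessis's trivialization theorem \cite{bes15} labels such points by chains. The use of that theorem for equivariant enumeration goes back to Bessis, and Douvropoulos \cite[Section 6]{dou18} proposed it as a route to Kreweras numbers. In the language of Frobenius manifolds, $\theta$ is a power of the Euler field and the eigenvalues of $M$ are the canonical coordinates \cite{dub96,hm99}, but we do not need this structure.

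Our arguments make no case distinctions, apart from Theorem \ref{thm:nar} and the section on $G(r,1,n)$. Some of the results that we quote do rely on the classification. The trivialization theorem is case-free for real groups \cite{dou18}, so the same is true of Theorem \ref{thm:park}. We do not construct analogues of limit symbols for the exceptional groups, so in general our numbers are indexed by parabolic subgroups rather than by $\Irr(W)$. Nor do we address the strong form of the parking conjecture, which concerns every possible $\theta$.

Section \ref{sec:not} fixes notation and Section \ref{sec:wg} recalls what we need about well-generated groups. In Section \ref{sec:krew} we define the $q$-Kreweras numbers and state the main theorems, which are proved in Sections \ref{sec:fix}--\ref{sec:weyl}. Section \ref{sec:limit} treats $G(r,1,n)$.

\section{Definitions and notations}\label{sec:not}
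We write $\mu_k$ for the group of $k$-th roots of unity and $\qbinom{n}{k}_y$ for the Gaussian binomial coefficient. A root of unity $\omega$ acts on the degree $i$ part of a graded vector space by $\omega^i$. Thus it acts on polynomials by $(\omega F)(x)=F(\omega x)$, and its trace on a finite-dimensional graded space $A$ is $\Hilb(A;\omega)$.

A vector field on a vector space $X$ is regarded both as a map $X\to X$ and as a derivation. Its degree is its degree as a map. The Euler field $E(x)=x$ has degree $1$.

Suppose that $F_1,\ldots,F_k\in\bC[X]$ have top-degree forms $\bar F_1,\ldots,\bar F_k$ which are a regular sequence. It is standard that the associated graded ring of $\bC[X]/(F_i)$ is $\bC[X]/(\bar F_i)$. Consequently
\begin{equation}\label{eq:gr}
\bC[X]/(F_1,\ldots,F_k)\simeq\bC[X]/(\bar F_1,\ldots,\bar F_k)
\end{equation}
as representations of any finite subgroup of $GL(X)$ which preserves the ideal $(F_i)$.

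From now on $W\subset GL(V)$ is a nontrivial irreducible complex reflection group generated by $n=\dim V$ reflections. A \emph{flat} is an intersection $X$ of reflecting hyperplanes. Let $\cA^X$ be the arrangement of hyperplanes of $X$ cut out by the reflecting hyperplanes, and let $X^\circ\subset X$ be its complement. By Steinberg's theorem, the stabilizer of each $x\in X^\circ$ is the parabolic subgroup $W_X$ fixing $X$ pointwise, and $V^{W_X}=X$. Hence
\[N_X=\{w\in W\mid wX=X\}/W_X\]
acts freely on $X^\circ$. The \emph{type} of $x\in X^\circ$, and of the orbit $Wx$, is the $W$-orbit of $X$.

\section{Well-generated reflection groups}\label{sec:wg}
\subsection{The discriminant matrix}
Let $f_1,\ldots,f_n$ be basic invariants of degrees $d_1\leq\cdots\leq d_n=h$, and let $\pi=(f_1,\ldots,f_n)\colon V\to\bC^n$ be the quotient map. Scalars act on $\bC^n$ by $\lambda\cdot\pi(x)=\pi(\lambda x)$. Put $\be=(0,\ldots,0,1)$.

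The $W$-invariant polynomial vector fields form a free $\bC[V]^W$-module with a basis $\xi_1,\ldots,\xi_n$, where $\deg\xi_j=h+1-d_j$. The \emph{discriminant matrix} $M=(\xi_j(f_i))_{i,j}$ is a matrix of polynomials on $\bC^n$. Its determinant is a reduced equation of the image of the reflecting hyperplanes. By \cite[Theorem 2.4]{bes15} we can arrange that $M=M_0+f_nM_1$, where $M_0$ and $M_1$ do not involve $f_n$ and $M_1$ is triangular with nonzero constant diagonal. After changing the basis $(\xi_j)$ by $M_1^{-1}$ we have
\begin{equation}\label{eq:flat}
M(p-u\be)=M(p)-uI\qquad(p\in\bC^n,\ u\in\bC).
\end{equation}
Since $\xi_n$ has degree $1$, it is a multiple of $E$, and \eqref{eq:flat} gives $\xi_n=E/h$.

Let $\Sigma(p)$ be the multiset of eigenvalues of $M(p)$. The line $u\mapsto p-u\be$ meets the discriminant precisely for $u\in\Sigma(p)$. The entry $M_{ij}$ has degree $h+d_i-d_j$, so $\Sigma(\lambda\cdot p)=\lambda^h\Sigma(p)$.

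\subsection{Non-crossing partitions}
Fix $v\in V$ with $\pi(v)=-\be$. This vector is regular, and there is a unique $c\in W$ with $cv=e^{2\pi i/h}v$. It is a Coxeter element; it has $V^c=0$, and its length $\ell(c)$ with respect to all reflections is $n$ \cite[Section 7]{bes15}. A factorization $c=c_1\cdots c_m$ is \emph{reduced} if $\sum\ell(c_i)=n$. In that case $\codim V^{c_i}=\ell(c_i)$ for all $i$, because $\codim V^{c_i}\leq\ell(c_i)$ and $\sum\codim V^{c_i}\geq n$.

Write $w\leq w'$ if $\ell(w)+\ell(w^{-1}w')=\ell(w')$. For $s\geq1$ let $\NC^{(s)}(W)$ be the set of chains $w_\bullet=(w_1\leq\cdots\leq w_s\leq c)$. Setting $\delta_i=w_i^{-1}w_{i+1}$, with $w_{s+1}=c$, identifies chains with reduced factorizations $c=w_1\delta_1\cdots\delta_s$. The \emph{type} of $w_\bullet$ is the $W$-orbit of $V^{w_1}$, which is a flat (see Lemma \ref{lem:label}). Following \cite{arm09}, we let the generator $\zeta=e^{-2\pi i/sh}$ of $\mu_{sh}$ act on $\NC^{(s)}(W)$ by
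\[(\delta_1,\ldots,\delta_s)\mapsto(c\delta_sc^{-1},\delta_1,\ldots,\delta_{s-1}).\]

The set $\Park^{(s)}(W)$ of non-crossing parking functions \cite{arr15,rho14} consists of the classes $[g,w_\bullet]$, where $w_\bullet\in\NC^{(s)}(W)$ and $g\in W$ is taken modulo the pointwise stabilizer of $V^{w_1}$ on the right. The group $W$ acts by left multiplication, and $\zeta[g,w_\bullet]=[gw_sc^{-1},\zeta w_\bullet]$.

\subsection{The trivialization theorem}
Let $p\in\bC^n$. As $\tau\to\infty$ we have $\tau^{-1}\cdot(p-\tau^h\be)\to-\be$, and $\pi$ is a local isomorphism at $v$. So for large $|\tau|$ there is a unique holomorphic function $\sigma_p(\tau)\in V$ with $\pi(\sigma_p(\tau))=p-\tau^h\be$ and $\sigma_p(\tau)/\tau\to v$. By uniqueness,
\begin{equation}\label{eq:sigma}
\sigma_p(e^{2\pi i/h}\tau)=c\,\sigma_p(\tau),\qquad\sigma_{\lambda\cdot p}(\lambda\tau)=\lambda\sigma_p(\tau).
\end{equation}
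Fix a large $\tau_0$. If $\gamma$ is a loop in $\bC\setminus\Sigma(p)$ based at $\tau_0^h$, then the lift of $p-\gamma\be$ which starts at $\sigma_p(\tau_0)$ ends at $\rho_p(\gamma)\sigma_p(\tau_0)$ for a unique $\rho_p(\gamma)\in W$. The map $\rho_p$ is a homomorphism, and it sends the large counterclockwise circle to $c$.

A \emph{distinguished system} around distinct points $u_1,\ldots,u_m$ consists of loops $\gamma_1,\ldots,\gamma_m$ with disjoint simple tails, such that $\gamma_i$ encircles $u_i$ once counterclockwise and $\gamma_1\cdots\gamma_m$ is the large circle.

\begin{thm}[Bessis {\cite[Theorem 7.20]{bes15}}; see also \cite{dou18}]\label{thm:bes}
Let $\Sigma$ be a multiset of size $n$ in which $u_i$ has multiplicity $n_i\geq0$, where $\sum n_i=n$. For any distinguished system, $p\mapsto(\rho_p(\gamma_1),\ldots,\rho_p(\gamma_m))$ is a bijection from $\{p\mid\Sigma(p)=\Sigma\}$ to the set of factorizations $c=c_1\cdots c_m$ with $\ell(c_i)=n_i$.
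\end{thm}

Bessis states this for multisets with sum zero and for one particular distinguished system. The form above follows by translating along $\be$, and because any two distinguished systems differ by Hurwitz moves, which act bijectively on factorizations. In particular $p\mapsto\Sigma(p)$ has finite fibers, and $M(p)$ is nilpotent only for $p=0$.

\section{$q$-Kreweras numbers attached to flats}\label{sec:krew}
\subsection{Definition and closed formula}
Let $X$ be a flat of dimension $k$, and let $D(X)$ be the $\bC[X]$-module of polynomial vector fields on $X$ tangent to every member of $\cA^X$. This module is free of rank $k$ \cite{ot92,hr13}. The degrees $b_1,\ldots,b_k\geq1$ of a homogeneous basis are the Orlik--Solomon exponents of $X$. The quotient $U=D(X)/\bC[X]_+D(X)=\bigoplus_bU_b$ is a graded representation of $N_X$. We define
\begin{equation}\label{eq:def}
\Krew(W,X,t;q)=\frac{1}{|N_X|}\sum_{w\in N_X}\frac{\prod_b\det(1-q^{t-b}w\mid U_b)}{\det(1-qw\mid X)}.
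\end{equation}
This depends only on the $W$-orbit of $X$. Below we always identify $U$ with a graded $N_X$-stable subspace of $D(X)$, so that $D(X)=\bC[X]\otimes U$.

\begin{prop}\label{prop:prod}
If $N_X$ acts on $X$ as a reflection group with degrees $a_1,\ldots,a_k$, then
\[\Krew(W,X,t;q)=\prod_{i=1}^k\frac{[t-b_i]}{[a_i]}.\]
\end{prop}
\begin{proof}
By Molien's formula it is enough to show that a reflection $w\in N_X$ acts trivially on $U$. Its mirror $K=\ker\alpha$ belongs to $\cA^X$, since $N_X$ acts freely on $X^\circ$. Choose $y\in K$ on no other member of $\cA^X$. Near $y$ the module $D(X)$ is generated by the constant fields along $K$ and by $\alpha\,\partial$, where $\partial$ is the other eigendirection of $w$. These fields are $w$-invariant, so $w$ acts trivially on $D(X)/\fm_yD(X)\simeq U$.
\end{proof}

The hypothesis holds for all flats of the coincidental Coxeter groups. Comparing with the formulas in \cite[Sections 4--7]{kim20}, one sees that Kim's number for the parabolic subgroup $W_X$ is a power of $q$ times ours. The first real case not covered by \cite{rs18,kim20} at all is $H_4$, where the data in \cite{how80} and \cite[Appendix C]{ot92} give the following.
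\begin{center}
\begin{tabular}{|c|c|c|}\hline
$W_X$&$N_X$&$\Krew(W,X,t;q)$\\\hline
trivial&$H_4$&$[t-1][t-11][t-19][t-29]/([2][12][20][30])$\\
$A_1$&$H_3$&$[t-1][t-11][t-19]/([2][6][10])$\\
$A_1\times A_1$&$I_2(4)$&$[t-1][t-11]/([2][4])$\\
$A_2$&$I_2(6)$&$[t-1][t-11]/([2][6])$\\
$I_2(5)$&$I_2(10)$&$[t-1][t-9]/([2][10])$\\
each type of rank $3$&$A_1$&$[t-1]/[2]$\\
$H_4$&trivial&$1$\\\hline
\end{tabular}
\end{center}

\subsection{Positivity}
We call $t\geq1$ \emph{very good} if there is a $W$-equivariant homogeneous polynomial map $\theta\colon V\to V$ of degree $t$ with $\theta^{-1}(0)=\{0\}$. In that case let $\cH_t$ be the quotient of $\bC[V]$ by the components of $\theta$. The Koszul complex shows that, as a graded representation,
\begin{equation}\label{eq:H}
\cH_t=\sum_{j=0}^n(-q^t)^j\,\bC[V]\otimes\wedge^jV^*.
\end{equation}
By \cite{sw26}, $t$ is very good exactly when the right side is a genuine finite-dimensional representation, so our terminology agrees with \cite{kim20}. Theorem \ref{thm:park} will show directly that $sh+1$ is very good.

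\begin{thm}\label{thm:pos}
If $t$ is very good, then $\Krew(W,X,t;q)\in\bN[q]$ for every flat $X$.
\end{thm}

\subsection{Relation with $q$-Narayana numbers}
The group $W$ is \emph{coincidental} if $d_i=d_1+(i-1)a$ for some $a>0$. Its $q$-Narayana numbers \cite{rss21} are then
\[\Nar(W,k,t;q)=q^{(t-ak-1)(n-k)}\qbinom{n}{k}_{q^a}\prod_{i=0}^{k-1}\frac{1-q^{t-1-ai}}{1-q^{d_1+ai}}.\]

\begin{thm}[cf.\ {\cite[Theorem 3.5]{kim20}}]\label{thm:nar}
Let $W$ be coincidental, $t=sh+1$, and $\omega\in\mu_{sh}$. Then $\Nar(W,k,t;\omega)$ is the number of chains in $\NC^{(s)}(W)$ with $\dim V^{w_1}=k$ which are fixed by $\omega$. Moreover
\[\Nar(W,k,t;q)\equiv\sum_X\Krew(W,X,t;q)\pmod{q^{sh}-1},\]
where $X$ runs over representatives of the orbits of $k$-dimensional flats.
\end{thm}

\subsection{Cyclic sieving}
\begin{thm}[cf.\ {\cite[Theorem 3.6]{kim20}}]\label{thm:cyc}
Let $W$ be any irreducible well-generated complex reflection group, $X$ a flat, $s\geq1$, and $\omega\in\mu_{sh}$. Then $\Krew(W,X,sh+1;\omega)$ is the number of chains in $\NC^{(s)}(W)$ of type $X$ which are fixed by $\omega$.
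\end{thm}

For a Weyl group, Sommers \cite{som11} defined polynomials $f_{e,\phi}(t;q)$, which we recall in Section \ref{sec:weyl}. Here $e$ is a nilpotent element and $\phi$ is a character of its component group. The $q$-Kreweras numbers of \cite{rs18} are the $f_{e,1}$. Let $e_X$ be a regular nilpotent element of the Levi subalgebra centralizing $X$.

\begin{thm}[{\cite[Conjecture 1.4]{rs18}}]\label{thm:weyl}
Let $W$ be an irreducible Weyl group, $s\geq1$, and $\omega\in\mu_{sh}$. Then $f_{e_X,1}(sh+1;\omega)$ is the number of chains in $\NC^{(s)}(W)$ of type $X$ which are fixed by $\omega$.
\end{thm}

Both results rest on the following theorem. If $\theta$ has degree $sh+1$, then $\mu_{sh}$ acts by scalars on $V^\theta=\{x\in V\mid\theta(x)=x\}$.

\begin{thm}\label{thm:park}
For every $s\geq1$, the map
\[\theta=h\sum_{j=1}^n(M^s\be)_j\,\xi_j\]
is $W$-equivariant and homogeneous of degree $sh+1$, and $\theta^{-1}(0)=\{0\}$. Furthermore:
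\begin{enumerate}
\item the differential of $\theta-E$ is invertible at each point of $V^\theta$;
\item there is a $W\times\mu_{sh}$-equivariant bijection $\Park^{(s)}(W)\to V^\theta$ which sends $[g,w_\bullet]$ into $g(V^{w_1})^\circ$.
\end{enumerate}
In particular, $\NC^{(s)}(W)\simeq V^\theta/W$ as $\mu_{sh}$-sets, compatibly with types.
\end{thm}

\begin{rmk}
For real $W$, complex conjugation of $\theta$ exchanges the actions of $\zeta$ and $\zeta^{-1}$, so the choice of generator is immaterial for the parking conjecture. In general, (1) and \eqref{eq:gr} give
\begin{equation}\label{eq:HV}
\cH_{sh+1}\simeq\bC[V^\theta]\qquad\text{as representations of }W\times\mu_{sh}.
\end{equation}
Taking $W$-invariants recovers the cyclic sieving theorem of \cite{br11,km13}.
\end{rmk}

\section{The fixed point model}\label{sec:fix}
In this section we prove Theorem \ref{thm:park}. We compare both sides with the set
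\[Z=\{p\in\bC^n\mid\text{every element of }\Sigma(p)\text{ lies in }\{0\}\cup\mu_s\},\]
which is stable under $\mu_{sh}$.

\subsection{Labeling by chains}
\begin{lem}\label{lem:label}
There is a $\mu_{sh}$-equivariant bijection $Z\to\NC^{(s)}(W)$, $p\mapsto w_\bullet$, together with a choice of points $x(p)\in\pi^{-1}(p)$, such that $V^{w_1}$ is a flat,
\[x(p)\in(V^{w_1})^\circ,\qquad\text{and}\qquad\zeta x(p)=w_sc^{-1}x(\zeta\cdot p).\]
\end{lem}
\begin{proof}
Let $p\in Z$. The point $p-\tau^h\be$ avoids the discriminant unless $\tau\in\{0\}\cup\mu_{sh}$, so $\sigma_p$ extends to $|\tau|>1$. For $j\in\bZ$ let $S_j$ be the open sector between the consecutive rays $\bR_{>0}\zeta^j$ and $\bR_{>0}\zeta^{j+1}$; these sectors are numbered clockwise. Then $\sigma_p$ extends from $S_j\cap\{|\tau|>1\}$ to a lift $\sigma_{p,j}$ on $S_j$. Since $\pi$ is finite, $\sigma_{p,j}(\tau)$ tends to a point $x_j(p)\in\pi^{-1}(p)$ as $\tau\to0$.

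The continuation of $\sigma_{p,j-1}$ across the segment $(0,1)\zeta^j$ equals $\delta_j\sigma_{p,j}$ for a unique $\delta_j=\delta_j(p)\in W$. Thus $x_{j-1}=\delta_jx_j$. By \eqref{eq:sigma} we have $\sigma_{p,j+s}(\zeta^s\tau)=c^{-1}\sigma_{p,j}(\tau)$ and $\sigma_{\zeta\cdot p,j+1}(\zeta\tau)=\zeta\sigma_{p,j}(\tau)$. Therefore
\begin{align}
\delta_{j+s}&=c^{-1}\delta_jc,&x_{j+s}&=c^{-1}x_j,\label{eq:per}\\
\delta_j(\zeta\cdot p)&=\delta_{j-1}(p),&x_j(\zeta\cdot p)&=\zeta x_{j-1}(p).\label{eq:rot}
\end{align}

Take a large $\tau_0\in S_0$. In the plane of $u=\tau^h$, let $\gamma_0$ be the loop around $0$ whose tail runs radially inward from $\tau_0^h$. For $1\leq j\leq s$, let $\gamma_j$ be the loop around $\zeta^{jh}$ whose tail is the image of the following path: go clockwise from $\tau_0$ along a large circle to $\bR_{>0}\zeta^j$, and then go inward to $\zeta^j$. Up to homotopy $\gamma_0,\ldots,\gamma_s$ is a distinguished system, and $\rho_p(\gamma_j)=\delta_j$ for $1\leq j\leq s$. Put $w_1=\rho_p(\gamma_0)$. Apply Theorem \ref{thm:bes} to all multisets supported on $\{0\}\cup\mu_s$. It shows that $p\mapsto(w_1,\delta_1,\ldots,\delta_s)$ is a bijection from $Z$ to the reduced factorizations of $c$ with $s+1$ factors, that is, to $\NC^{(s)}(W)$. It is equivariant by \eqref{eq:rot}, since $\delta_0=c\delta_sc^{-1}$.

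Set $x(p)=x_0(p)$. We have $\delta_0^{-1}=w_sc^{-1}$, so \eqref{eq:rot} gives
\[w_sc^{-1}x(\zeta\cdot p)=\zeta\delta_0^{-1}x_{-1}(p)=\zeta x(p).\]
Let $X$ be the flat with $x_0\in X^\circ$. By \eqref{eq:per}, $x_0=\delta_1\cdots\delta_sc^{-1}x_0=w_1^{-1}x_0$, and so $X\subset V^{w_1}$. The columns of $M(p)$ are the images under $d\pi$ of the vectors $\xi_j(x_0)\in V^{W_X}=X$. Hence $M(p)$ has rank at most $\dim X$, and $0$ occurs in $\Sigma(p)$ at least $\codim X$ times. This multiplicity is $\ell(w_1)=\codim V^{w_1}$. We conclude that $X=V^{w_1}$.
\end{proof}

\subsection{Polynomials in the discriminant matrix}
For a polynomial $P(z)=zP_1(z)$ define the $W$-invariant vector field
\[\eta_P=\sum_{j=1}^n(P_1(M)\be)_j\,\xi_j.\]
Its image under $\pi$ is the vector field $P(M)\be$ on $\bC^n$. If $\varphi$ is holomorphic near $\Sigma(\pi(x))$, then $T_\varphi=\sum_{\lambda\in\Sigma(\pi(\cdot))}\varphi(\lambda)$ is a holomorphic function near $x$.

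\begin{lem}\label{lem:flow}
We have $\eta_P(T_\varphi)=T_{P\varphi'}$.
\end{lem}
\begin{proof}
Since $\det M$ is reduced, \eqref{eq:flat} shows that $M$ has simple eigenvalues on a dense open set. It suffices to work near a point $p$ of this set, and to show that each local eigenvalue function $\lambda$ satisfies $d\lambda_p(P(M(p))\be)=P(\lambda(p))$.

Put $u=\lambda(p)$ and $p'=p-u\be$. By \eqref{eq:flat} we have $d\lambda(\be)=1$, and $\lambda_0(y)=\lambda(y+u\be)-u$ is a local equation of the discriminant at $p'$. Choose $x'\in\pi^{-1}(p')$ and a reflecting hyperplane $H\ni x'$. Then $\lambda_0\circ\pi$ vanishes on $H$ near $x'$, and $\xi_j(x')\in H$ for all $j$. So $d\lambda_0$ at $p'$ annihilates the columns of $M(p')=M(p)-uI$. In other words $d\lambda_p\circ M(p)=u\,d\lambda_p$, and therefore $d\lambda_p(P(M(p))\be)=P(u)\,d\lambda_p(\be)=P(u)$.
\end{proof}

\begin{prop}\label{prop:zero}
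Let $x\in V$ and $\Sigma=\Sigma(\pi(x))$.
\begin{enumerate}
\item If $\eta_P(x)=0$, then $P$ vanishes on $\Sigma$.
\item If every element of $\Sigma$ is a simple root of $P$, then $\eta_P(x)=0$ and the differential of $\eta_P$ at $x$ is invertible.
\end{enumerate}
\end{prop}
\begin{proof}
Let $m_u$ be the multiplicity of $u\in\Sigma$. For (1), take $\varphi(z)=z$ near $u$ and $\varphi=0$ near the other eigenvalues. Lemma \ref{lem:flow} gives $m_uP(u)=0$.

For (2), put $\varphi_u(z)=\exp\left(P'(u)\int dz/P(z)\right)$ near $u$, and $\varphi_u=0$ near the other eigenvalues. Then $\varphi_u$ has a simple zero at $u$, and $P\varphi_u'=P'(u)\varphi_u$. For $1\leq k\leq m_u$ let $y_{u,k}=T_{\varphi_u^k}$. By Lemma \ref{lem:flow},
\begin{equation}\label{eq:eig}
\eta_P(y_{u,k})=kP'(u)\,y_{u,k},\qquad kP'(u)\neq0.
\end{equation}
The $y_{u,k}$ are the first $m_u$ power sums of the $m_u$ numbers $\varphi_u(\lambda)$ with $\lambda$ near $u$. So they all vanish at a point $x'$ near $x$ exactly when $\Sigma(\pi(x'))=\Sigma$. By Theorem \ref{thm:bes} there are finitely many such points. Thus $x$ is an isolated common zero of the $y_{u,k}$. By \eqref{eq:eig} these functions vanish along the integral curve of $\eta_P$ through $x$. That curve is therefore constant, and $\eta_P(x)=0$.

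Let $(\mathcal O,\fm)$ be the ring of holomorphic germs at $x$, and let $N\geq2$ exceed the finite number $\dim\mathcal O/(y_{u,k})$. The derivation $\eta_P$ preserves $\fm$, so it acts on $A=\mathcal O/\fm^N$. Its generalized eigenspaces satisfy $A_aA_b\subset A_{a+b}$. Choose generalized eigenvectors $z_1,\ldots,z_n\in\fm/\fm^N$ which give a basis of $\fm/\fm^2$. Then $A=\bC[z_1,\ldots,z_n]/(z_1,\ldots,z_n)^N$, and each $A_a$ is spanned by monomials. If the differential of $\eta_P$ were singular, we could assume that $z_1\in A_0$. The surjection $A\to\bC[z_1]/(z_1^N)$ which kills $z_2,\ldots,z_n$ would then kill every $A_a$ with $a\neq0$. By \eqref{eq:eig} it would kill all the $y_{u,k}$, contradicting the choice of $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:park}}
The polynomial $(M^s\be)_j$ has degree $sh+d_j-h$, so $\theta=h\eta_{z^{s+1}}$ has degree $sh+1$. If $\theta(x)=0$, then $M(\pi(x))$ is nilpotent by Proposition \ref{prop:zero}(1), and so $x=0$.

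Since $\xi_n=E/h$, we have $\theta-E=h\eta_P$ with $P=z^{s+1}-z$. The roots of $P$ are simple and form the set $\{0\}\cup\mu_s$. Proposition \ref{prop:zero} now proves (1) and shows that $V^\theta=\pi^{-1}(Z)$. Finally, send $[g,w_\bullet]$ to $g\,x(p)$, where $p\in Z$ corresponds to $w_\bullet$. By Lemma \ref{lem:label} this is a bijection onto $\pi^{-1}(Z)$ with the properties required in (2).\qed

\section{Well-generated groups}\label{sec:proofs}
Here we prove Theorems \ref{thm:pos}, \ref{thm:cyc}, and \ref{thm:nar}. Fix a flat $X$ and a basis $\xi^X_1,\ldots,\xi^X_k$ of $U$ with $\deg\xi_i^X=b_i$.

\subsection{Positivity}
Let $t$ be very good, with associated map $\theta$. An equivariant map preserves every flat, so $\theta|_X\in D(X)$. Write
\[\theta|_X=\sum_{i=1}^k\vartheta_i\,\xi^X_i,\qquad R_X=\bC[X]/(\vartheta_1,\ldots,\vartheta_k),\]
where $\vartheta_i$ is homogeneous of degree $t-b_i$. (This ring is an analogue for vector fields of the Solomon--Terao algebra \cite{ammn19}.) Since $\theta|_X$ is $N_X$-invariant, the $\vartheta_i$ define an equivariant map $U^*\to\bC[X]$.

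A common zero of the $\vartheta_i$ is a zero of $\theta$. So either some $\vartheta_i$ is a nonzero constant, or the $\vartheta_i$ are a regular sequence of positive degrees. In both cases $R_X$ is finite-dimensional and is resolved by the Koszul complex $\bC[X]\otimes\wedge^\bullet U^*$. Hence the graded trace of $w^{-1}$ on $R_X$ is the summand indexed by $w$ in \eqref{eq:def}. Averaging gives
\begin{equation}\label{eq:hilb}
\Krew(W,X,t;q)=\Hilb(R_X^{N_X};q),
\end{equation}
which proves Theorem \ref{thm:pos}.\qed

\subsection{Cyclic sieving}
Now let $t=sh+1$ and take $\theta$ from Theorem \ref{thm:park}. Write $E|_X=\sum\epsilon_i\xi_i^X$. The $\epsilon_i$ are constants, and $\epsilon_i=0$ unless $b_i=1$, in which case $\deg\vartheta_i=sh$. The vector field $\eta=(\theta-E)|_X$ equals $\sum(\vartheta_i-\epsilon_i)\xi^X_i$. At each of its zeros, the differential of $\eta$ is the restriction of that of $\theta-E$ to the stable subspace $X$, so it is invertible.

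\begin{lem}\label{lem:open}
The equations $\vartheta_i=\epsilon_i$ for $1\leq i\leq k$ define the reduced subscheme $V^\theta\cap X^\circ$ of $X$.
\end{lem}
\begin{proof}
Over $X^\circ$ the fields $\xi_i^X$ are a frame of the tangent bundle. There the equations define the zero scheme of $\eta$, which is reduced. Suppose that there is a solution $x$ on a hyperplane $\ker\alpha\in\cA^X$. Then $\eta(x)=0$. Each $\xi^X_i(\alpha)$ is divisible by $\alpha$, so $\eta(\alpha)\in\alpha\fm_x\subset\fm_x^2$. The differential of $\eta$ at $x$ is therefore singular, a contradiction.
\end{proof}

By Lemma \ref{lem:open} and \eqref{eq:gr}, we have $\bC[V^\theta\cap X^\circ]\simeq R_X$ as representations of $N_X\times\mu_{sh}$. (If some $\vartheta_i$ were a nonzero constant, both sides would be zero.) Take $N_X$-invariants and use \eqref{eq:hilb}. We find that $\Krew(W,X,t;\omega)$ is the number of points of $(V^\theta\cap X^\circ)/N_X$ fixed by $\omega$. This quotient is the set of $W$-orbits of type $X$ in $V^\theta$, so Theorem \ref{thm:cyc} follows from Theorem \ref{thm:park}.\qed

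\begin{rmk}
As $N_X$ acts freely on $X^\circ$, the number of chains of type $X$ is
\[\frac{\dim R_X}{|N_X|}=\frac{1}{|N_X|}\prod_{i=1}^k(sh+1-b_i).\]
\end{rmk}

\subsection{Relation with $q$-Narayana numbers}
Let $W$ be coincidental. Then $\xi_n,\xi_{n-1},\ldots,\xi_1$ have degrees $1,1+a,\ldots,1+(n-1)a$. The exponents of any $k$-dimensional flat are the first $k$ of these numbers; see \cite[Section 6.4 and Appendix C]{ot92} and \cite[Theorem 14]{mil15}.

For $K\in\cA^X$, the addition-deletion theorem \cite[Theorem 4.51]{ot92} shows that $\cA^X\setminus\{K\}$ is free, with the largest exponent of $X$ lowered by one. Multiplication by an equation of $K$ identifies its module of vector fields with the kernel of the restriction $D(X)\to D(K)$. A comparison of Hilbert series then shows that this restriction is surjective. Since the $\xi_j$ generate $D(V)$ \cite[Section 6.3]{ot92}, their restrictions generate $D(X)$ for every $X$. For degree reasons $\xi_n,\ldots,\xi_{n-k+1}$ restrict to a basis of $D(X)$. Their values at any $x\in X^\circ$ are thus a basis of $X$.

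Let $t=sh+1$ and $F(y;q)=\sum_jy^j\Hilb((\cH_t\otimes\wedge^jV)^W;q)$. By \eqref{eq:H} and \cite[Theorems 1.1 and 1.5]{rss21},
\begin{equation}\label{eq:rss}
F(y;q)=\sum_{k=0}^n\Nar(W,k,t;q)\prod_{i=0}^{k-1}(1+yq^{1+ai}).
\end{equation}
Descending induction on $k$ shows from this identity that $\Nar(W,k,t;q)\in\bZ[q^{\pm1}]$.

By \eqref{eq:HV}, the coefficient of $y^j$ in $F(y;\omega)$ is the trace of $\omega$ on the space of equivariant maps $V^\theta\to\wedge^jV$. Only the orbits $Wx$ fixed by $\omega$ contribute. Let $x\in X^\circ$ with $\dim X=k$. A vector of $\wedge^jV$ fixed by a reflection with mirror $H$ lies in $\wedge^jH$, so $(\wedge^jV)^{W_X}=\wedge^jX$. The $j$-fold wedge products of $\xi_n,\ldots,\xi_{n-k+1}$ therefore give a basis of the equivariant maps $Wx\to\wedge^jV$. Hence this orbit contributes $\prod_{i=0}^{k-1}(1+y\omega^{1+ai})$ to $F(y;\omega)$.

These products have distinct degrees in $y$. So \eqref{eq:rss} shows that $\Nar(W,k,t;\omega)$ counts the fixed orbits whose flats have dimension $k$. Theorem \ref{thm:nar} now follows from Theorems \ref{thm:park} and \ref{thm:cyc}.\qed

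\section{Weyl groups}\label{sec:weyl}
\subsection{Springer representations}
Let $G$ be a simple adjoint group over $\bC$ with Cartan subalgebra $V$, Weyl group $W$, and flag variety $\cB$. For a nilpotent $e\in\Lie G$, let $\cB_e$ be the Springer fiber and $A(e)$ the component group of $Z_G(e)$. The odd cohomology of $\cB_e$ vanishes \cite{dlp88}. We write
\[\sum_iq^iH^{2i}(\cB_e)=\sum_{\phi\in\Irr A(e)}Q_{e,\phi}\otimes\phi,\]
with the Springer action normalized so that $H^0$ is trivial. The term $Q_{e,\phi}$ is nonzero only if $(e,\phi)$ occurs in the Springer correspondence. The matrix expressing the nonzero $Q_{e,\phi}$ in terms of $\Irr(W)$ is triangular, with powers of $q$ on the diagonal \cite{lus86,sho88}. So they remain linearly independent when $q$ is specialized to a root of unity. The polynomials of Theorem \ref{thm:weyl} are defined by
\[\cH_t=\sum_{(e,\phi)}f_{e,\phi}(t;q)\,Q_{e,\phi}.\]
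By the Bala--Carter classification, $e_X$ and $e_{X'}$ are conjugate if and only if $X'\in W\cdot X$.

The next lemma is a twisted form of the induction theorem for Springer representations. Related formulas at roots of unity are in \cite{sho07}, and we use equivariant cohomology as in \cite{kp12}.

\begin{lem}\label{lem:ind}
Let $x\in X^\circ$ and $e=e_X$, and let $\omega$ be a root of unity with $\omega x\in Wx$. Then there is $a\in A(e)$ such that, for all $g\in W$,
\[\tr(g\omega\mid\bC[Wx])=\sum_i\omega^i\tr(ga\mid H^{2i}(\cB_e)).\]
\end{lem}
\begin{proof}
Let $L$ be the centralizer of $X$ in $G$ and $T$ its connected center, so that $\Lie T=X$. Choose $w\in W$ with $wx=\omega x$; then $wX=X$. The regular nilpotent elements of $\Lie L$ form one $L$-orbit. So we may multiply a representative of $w$ by an element of $L$ to obtain $\dot w\in Z_G(e)$. It normalizes $T$ and acts on $X$ as $w$. Let $a$ be its class in $A(e)$.

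Put $\cM=H_T^*(\cB_e)$, with degrees halved. By odd vanishing, $\cM$ is a free graded $\bC[X]$-module whose fiber at $0$ is $H^*(\cB_e)$. Since the Springer sheaf and its $W$-action are $G$-equivariant, $W$ acts $\bC[X]$-linearly on $\cM$ and commutes with $\dot w$. Moreover the natural map $\kappa\colon\bC[V]=H^*_G(\cB)\to\cM$ is $W$-equivariant \cite{lus88}, and $\dot w$ fixes its image.

The operator $\dot w\omega$ on $\cM$ is semilinear with respect to the substitution $y\mapsto\omega w^{-1}y$ on $X$, which fixes every multiple of $x$. Pull $\cM$ back along $z\mapsto zx$. We obtain a free graded $\bC[z]$-module on which $g\dot w\omega$ acts linearly and preserves degrees. Its trace is thus a constant. At $z=0$ this trace is the right side of the lemma.

It remains to identify the fiber at $z=1$. Since $x\in X^\circ$, the localization theorem identifies it with $H^*(\cB_e^T)$. Now $\cB^T$ is a disjoint union of $|W/W_X|$ flag varieties of $L$, and each contains exactly one point of $\cB_e$ because $e$ is regular in $\Lie L$. The values of $\kappa(F)$ at these points are the values of $F\in\bC[V]$ at the points of $Wx$. So $\kappa$ induces an isomorphism from $\bC[Wx]$ to the fiber, under which $g\omega$ corresponds to $g\dot w\omega$.
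\end{proof}

\subsection{Cyclic sieving}
Let $t=sh+1$ and $\omega\in\mu_{sh}$. By \eqref{eq:HV}, the character of $\cH_t$ at $q=\omega$ is $g\mapsto\sum_O\tr(g\omega\mid\bC[O])$, where $O$ runs over the $W$-orbits in $V^\theta$ fixed by $\omega$. Let $e_O$ and $a_O$ be the elements given by Lemma \ref{lem:ind}. Then
\[\sum_{(e,\phi)}f_{e,\phi}(t;\omega)\,Q_{e,\phi}|_{q=\omega}=\sum_O\sum_\phi\phi(a_O)\,Q_{e_O,\phi}|_{q=\omega}.\]
By linear independence, $f_{e,\phi}(t;\omega)=\sum\phi(a_O)$, summed over those $O$ for which $e_O$ is conjugate to $e$. For $e=e_X$ and $\phi=1$ this is the number of fixed orbits of type $X$. Theorem \ref{thm:weyl} follows from Theorem \ref{thm:park}.\qed

\section{Type $G(r,1,n)$}\label{sec:limit}
Let $W=G(r,1,n)$ with $r\geq2$, so that $h=rn$. The very good parameters are $t=rm+1$ with $m\in\bN$, and we may take $\theta(x)=(x_1^t,\ldots,x_n^t)$. Put $u=q^r$. For a partition $\mu$, let $l(\mu)$ be its length and $z(\mu)=\sum(i-1)\mu_i$.

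\subsection{Green functions attached to limit symbols}
We use plethystic notation in alphabets $Y_0,\ldots,Y_{r-1}$, indexed modulo $r$, with $\Omega=\sum_jh_j$. The irreducible representations $\chi^\lambda$ are indexed by $r$-tuples of partitions $\lambda=(\lambda^0,\ldots,\lambda^{r-1})$ of total size $n$. Their characteristics are $\ch\chi^\lambda=s_\lambda=\prod_ks_{\lambda^k}[Y_k]$, where $Y_k$ corresponds to the character of $\mu_r$ on $\bC x^k\subset\bC[x]$.

Shoji's algorithm for limit symbols \cite{sho04,sho18} produces two unitriangular families of Kostka functions $K^\pm$, which coincide for $r=2$. We use the Green functions
\[Q_\lambda=q^{a(\lambda)}\sum_{\lambda'}K^-_{\lambda',\lambda}(q^{-1})\chi^{\lambda'},\qquad a(\lambda)=\sum_k\bigl(rz(\lambda^k)+k|\lambda^k|\bigr).\]
This is the family whose last member is the coinvariant algebra. As in \cite{kim20}, define $\Krew(W,\chi^\lambda,t;q)$ to be the coefficient of $Q_\lambda$ in $\cH_t$.

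Shoji \cite[Section 7]{sho18} proved that $K^-$ is given by the partition function of Finkelberg and Ionov. Explicitly, read $\lambda$ as the sequence $(\lambda^0_1,\ldots,\lambda^{r-1}_1,\lambda^0_2,\ldots,\lambda_n^{r-1})$, with positions $0,\ldots,rn-1$. Then $q^{-a(\lambda)}\ch Q_\lambda$ is the coefficient of $z^\lambda$ in
\[\prod_i\Omega[z_iY_i]\prod_{i<j,\ j\equiv i}(1-z_j/z_i)\prod_{i<j,\ j\equiv i+1}(1-q^{-1}z_j/z_i)^{-1},\]
where congruences are modulo $r$. Following \cite{os22}, define operators $B^k_j$ by
\[\sum_jz^jB^k_jF=\Omega[zY_k]\,F[Y_k-z^{-1},\,Y_{k+1}+q^{-1}z^{-1}],\]
the other alphabets being unchanged. Composing these generating functions produces the product above, and so
\begin{equation}\label{eq:vertex}
\ch Q_\lambda=q^{a(\lambda)}\bigl(B^0_{\lambda^0_1}\cdots B^{r-1}_{\lambda^{r-1}_1}\bigr)\cdots\bigl(B^0_{\lambda^0_n}\cdots B^{r-1}_{\lambda^{r-1}_n}\bigr)1.
\end{equation}

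\subsection{$q$-Kreweras numbers and their properties}
A parabolic subgroup $P$ is conjugate to $G(r,1,b)\times\mathfrak S_{a_1}\times\cdots\times\mathfrak S_{a_k}$ with $a_1\geq\cdots\geq a_j>b\geq a_{j+1}\geq\cdots\geq a_k$. Extending Kim's map, we set $\Phi(P)=\chi^{(\mu,\emptyset,\ldots,\emptyset,\nu)}$, where
\[\mu=(b^{j+1},a_{j+1},\ldots,a_k),\qquad\nu=(a_1-b,\ldots,a_j-b).\]
For any bipartition $(\mu,\nu)$, let $l=\max\{l(\mu)-1,l(\nu)\}$. For $i\geq1$ let $m_i$ be the integer part of half the multiplicity of $i$ in $(\mu_1+\nu_1,\,\nu_1+\mu_2,\,\mu_2+\nu_2,\ldots)$.

\begin{thm}\label{thm:limit}
Let $t=rm+1$.
\begin{enumerate}
\item $\Krew(W,\chi^\lambda,t;q)=0$ unless $\lambda=(\mu,\emptyset,\ldots,\emptyset,\nu)$. In that case it equals
\[u^{m(n-l)+\binom l2+\sum_i\binom{m_i+1}{2}-2z(\mu)-2z(\nu)-|\nu|}\,\frac{\prod_{j=0}^{l-1}(u^{m-j}-1)}{\prod_i\prod_{j=1}^{m_i}(u^j-1)}.\]
\item These numbers lie in $\bZ[q]$. A nonzero one lies in $\bN[q]$ if and only if $\chi^\lambda$ is in the image of $\Phi$.
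\item $\Nar(W,k,t;q)$ is the sum of $\Krew(W,\chi^\lambda,t;q)$ over those $\lambda$ for which $V^*$ has multiplicity $k$ in $Q_\lambda|_{q=1}$.
\item For $\omega\in\mu_{sh}$, the value $\Krew(W,\Phi(W_X),sh+1;\omega)$ is the number of chains in $\NC^{(s)}(W)$ of type $X$ fixed by $\omega$.
\end{enumerate}
\end{thm}
\begin{proof}
For $r=2$ these are Theorems 5.5 and 3.3--3.6 of \cite{kim20}. (The divisibility condition in Theorem 3.6 there should read $d\mid sh$, as in its proof.) We reduce to that case. Put $Y=\sum_{k=1}^{r-1}q^kY_k$. Since $\cH_t=(\bC[x]/(x^t))^{\otimes n}$, we have
\begin{equation}\label{eq:chH}
\ch\cH_t=h_n\bigl[(1+u+\cdots+u^m)Y_0+(1+u+\cdots+u^{m-1})Y\bigr].
\end{equation}
Let $F=F[Y_0,Y]$ depend only on $Y_0$ and $Y$. Then
\begin{align*}
\textstyle\sum_jz^jB^0_jF&=\Omega[zY_0]\,F[Y_0-z^{-1},\,Y+z^{-1}],\\
\textstyle\sum_jz^jB^{r-1}_jF&=\Omega[zY_{r-1}]\,F[Y_0+q^{-1}z^{-1},\,Y-q^{r-1}z^{-1}].
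\end{align*}
For $1\leq k\leq r-2$, the substitution in $B^k_0$ fixes both $Y_0$ and $Y$. So if $F'$ depends only on $Y_0$, $Y$, and the $Y_i$ with $i>k+1$, then
\[B^k_0\bigl(\Omega[yY_{k+1}]F'\bigr)=\Omega[q^{-1}yY_k]\,\Omega[yY_{k+1}]F'.\]
Applying this for $k=r-2,\ldots,1$ turns the factor $\Omega[zY_{r-1}]$ into $\Omega[q^{1-r}zY]$. Hence $B^1_0\cdots B^{r-2}_0B^{r-1}_jF=q^{-(r-1)j}C_jF$, where
\[\textstyle\sum_jy^jC_jF=\Omega[yY]\,F[Y_0+u^{-1}y^{-1},\,Y-y^{-1}].\]
For $\lambda=(\mu,\emptyset,\ldots,\emptyset,\nu)$, equation \eqref{eq:vertex} becomes
\begin{equation}\label{eq:chQ}
\ch Q_\lambda=u^{z(\mu)+z(\nu)}\,B^0_{\mu_1}C_{\nu_1}\cdots B^0_{\mu_n}C_{\nu_n}1.
\end{equation}

As symmetric functions of $Y_0$ and $Y$ over $\bQ(u)$, the right sides of \eqref{eq:chH} and \eqref{eq:chQ} do not depend on $r$. The expansion of $\cH_{2m+1}$ for $r=2$ is therefore an identity over $\bQ(u)$ which holds for every $r$. Since the $Q_\lambda$ are a basis, this proves (1), and (2) follows.

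The multiplicity of $V^*$ in $Q_\lambda|_{q=1}$ is the coefficient of $s_{(n-1)}[Y_0]s_{(1)}[Y]$ in \eqref{eq:chQ} at $u=1$. This is independent of $r$, and so is
\[\Nar(W,k,t;q)=u^{(m-k)(n-k)}\qbinom nk_u\qbinom mk_u\]
as a function of $u$. This gives (3).

For (4), let $W_X$ have parameters $b,a_1,\ldots,a_k$, and let $n_i$ be the number of $a_j$ equal to $i$. Then $N_X=\prod_iG(r,1,n_i)$, and the exponents of $X$ are $1,r+1,\ldots,(k-1)r+1$. By Proposition \ref{prop:prod},
\[\Krew(W,X,t;q)=\frac{\prod_{j=0}^{k-1}(1-u^{m-j})}{\prod_i\prod_{j=1}^{n_i}(1-u^j)}.\]
So both $\Krew(W,X,t;q)$ and $\Krew(W,\Phi(W_X),t;q)$ are polynomials in $u$ independent of $r$. Take $m=sn$. For $r=2$ they agree whenever $u^{sn}=1$, by Theorem \ref{thm:cyc} and \cite[Theorem 3.6]{kim20}. Hence they agree at $q=\omega$ for every $r$, and (4) follows from Theorem \ref{thm:cyc}.
\end{proof}

\begin{thebibliography}{AMMN19}
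\bibitem[AMMN19]{ammn19} T. Abe, T. Maeno, S. Murai, and Y. Numata, \emph{Solomon--Terao algebra of hyperplane arrangements}, J. Math. Soc. Japan \textbf{71} (2019).
\bibitem[Arm09]{arm09} D. Armstrong, \emph{Generalized noncrossing partitions and combinatorics of Coxeter groups}, Mem. Amer. Math. Soc. \textbf{202} (2009).
\bibitem[ARR15]{arr15} D. Armstrong, V. Reiner, and B. Rhoades, \emph{Parking spaces}, Adv. Math. \textbf{269} (2015).
\bibitem[AR04]{ar04} C. Athanasiadis and V. Reiner, \emph{Noncrossing partitions for the group $D_n$}, SIAM J. Discrete Math. \textbf{18} (2004).
\bibitem[Bes15]{bes15} D. Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. \textbf{181} (2015).
\bibitem[BR11]{br11} D. Bessis and V. Reiner, \emph{Cyclic sieving of noncrossing partitions for complex reflection groups}, Ann. Comb. \textbf{15} (2011).
\bibitem[DLP88]{dlp88} C. De Concini, G. Lusztig, and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. \textbf{1} (1988).
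\bibitem[Dou18]{dou18} T. Douvropoulos, \emph{Lyashko--Looijenga morphisms and primitive factorizations of Coxeter elements}, arXiv:1808.10395.
\bibitem[DJV23]{djv23} T. Douvropoulos and M. Josuat-Verg\`es, \emph{The generalized cluster complex: refined enumeration of faces and related parking spaces}, SIGMA \textbf{19} (2023).
\bibitem[Dub96]{dub96} B. Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math. 1620, Springer, 1996.
\bibitem[GG12]{gg12} I. Gordon and S. Griffeth, \emph{Catalan numbers for complex reflection groups}, Amer. J. Math. \textbf{134} (2012).
\bibitem[HM99]{hm99} C. Hertling and Yu. Manin, \emph{Weak Frobenius manifolds}, Int. Math. Res. Not. (1999).
\bibitem[HR13]{hr13} T. Hoge and G. R\"ohrle, \emph{Reflection arrangements are hereditarily free}, Tohoku Math. J. \textbf{65} (2013).
\bibitem[How80]{how80} R. Howlett, \emph{Normalizers of parabolic subgroups of reflection groups}, J. London Math. Soc. \textbf{21} (1980).
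\bibitem[Kim20]{kim20} D. Kim, \emph{$q$-Kreweras numbers for coincidental Coxeter groups attached to limit symbols}, arXiv:2012.08076.
\bibitem[KM13]{km13} C. Krattenthaler and T. M\"uller, \emph{Cyclic sieving for generalised non-crossing partitions associated with complex reflection groups of exceptional type}, Advances in Combinatorics, Springer, 2013; details in arXiv:1001.0030.
\bibitem[KP12]{kp12} S. Kumar and C. Procesi, \emph{An algebro-geometric realization of equivariant cohomology of some Springer fibers}, J. Algebra \textbf{368} (2012).
\bibitem[Lus86]{lus86} G. Lusztig, \emph{Character sheaves V}, Adv. Math. \textbf{61} (1986).
\bibitem[Lus88]{lus88} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras I}, Publ. Math. IH\'ES \textbf{67} (1988).
\bibitem[Mil15]{mil15} A. Miller, \emph{Foulkes characters for complex reflection groups}, Proc. Amer. Math. Soc. \textbf{143} (2015).
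\bibitem[OT92]{ot92} P. Orlik and H. Terao, \emph{Arrangements of hyperplanes}, Springer, 1992.
\bibitem[OS22]{os22} D. Orr and M. Shimozono, \emph{Quiver Hall--Littlewood functions and Kostka--Shoji polynomials}, Pacific J. Math. \textbf{319} (2022); arXiv:1704.05178.
\bibitem[RSS21]{rss21} V. Reiner, A. Shepler, and E. Sommers, \emph{Invariant theory for coincidental complex reflection groups}, Math. Z. \textbf{298} (2021); arXiv:1908.02663.
\bibitem[RS18]{rs18} V. Reiner and E. Sommers, \emph{Weyl group $q$-Kreweras numbers and cyclic sieving}, Ann. Comb. \textbf{22} (2018); arXiv:1605.09172.
\bibitem[Rho14]{rho14} B. Rhoades, \emph{Parking structures: Fuss analogs}, J. Algebraic Combin. \textbf{40} (2014).
\bibitem[Rho17]{rho17} B. Rhoades, \emph{Evidence for parking conjectures}, J. Combin. Theory Ser. A \textbf{146} (2017).
\bibitem[Sho88]{sho88} T. Shoji, \emph{Geometry of orbits and Springer correspondence}, Ast\'erisque \textbf{168} (1988).
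\bibitem[Sho04]{sho04} T. Shoji, \emph{Green functions attached to limit symbols}, Adv. Stud. Pure Math. \textbf{40} (2004).
\bibitem[Sho07]{sho07} T. Shoji, \emph{A variant of the induction theorem for Springer representations}, J. Algebra \textbf{311} (2007).
\bibitem[Sho18]{sho18} T. Shoji, \emph{Kostka functions associated to complex reflection groups and a conjecture of Finkelberg--Ionov}, Sci. China Math. \textbf{61} (2018); arXiv:1702.02711.
\bibitem[Som11]{som11} E. Sommers, \emph{Exterior powers of the reflection representation in Springer theory}, Transform. Groups \textbf{16} (2011).
\bibitem[Sta25]{sta25} J. Stack, \emph{Parking spaces for complex reflection groups}, arXiv:2502.01970.
\bibitem[SW26]{sw26} J. Stack and N. Williams, \emph{Posh parking spaces}, arXiv:2610.07280.
\end{thebibliography}

\end{document}
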